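\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\ff}{\mathfrak f}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\LH}{LH}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1. #2.}\ }

\title{Quasi-polynomial bounds for leg--hypotenuse Pythagorean pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\LH(r)$ be the least $N$ such that every $r$-colouring of
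$\{1,\ldots,N\}$ gives the same colour to a leg and the hypotenuse of some
integer right triangle. We prove that, for large $r$,
\[
 r^{c\log\log r}\le \LH(r)\le\exp\bigl((\log r)^C\bigr).
\]
The upper bound follows from a density theorem in a box of prime powers on
$N$ primes. Its decay $\exp(-N^c)$ is optimal apart from the value of $c$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and motivations}

A question of Erd\H os and Graham asks for a monochromatic solution of
$x^2+y^2=z^2$ in every finite colouring of the positive integers. Heule,
Kullmann and Marek \cite{HKM} answered it for two colours by computer, and
Leng \cite{Leng} has given a proof of that case by hand. Azevedo and Moreira
\cite{AM} treated colourings defined by completely multiplicative functions.

For any number of colours, one may prescribe the colour of only two sides.
Building on Frantzikinakis and Host \cite{FH}, Frantzikinakis, Klurman and
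Moreira \cite{FKM} solved both problems of this kind. Two legs can be given
the same colour, and so can a leg and the hypotenuse. Their theorems are
qualitative.

Xiao \cite{X1} began the quantitative theory. In the box of products of the
first $N$ primes with exponents below $N$, he showed that a set without two
legs has density $O((\log\log N)^{-1/1296})$. This gives a triple-exponential
bound for the corresponding colouring problem. There is a limit to how far
such results can be improved, because the legs of a right triangle have
different $2$-adic valuations. The Ramsey number for two legs is therefore
at least exponential, and the extremal density in the box is at least $1/N$.
A larger lower bound is proved in \cite{X2}.

No such obstruction separates a leg from the hypotenuse. We show that this
pair obeys much stronger bounds than two legs can. Its Ramsey number is
quasi-polynomial, and its extremal density in a suitable box decays like a
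stretched exponential. We know of no explicit bound for either quantity in
the literature.

\subsection{Prime boxes and the main results}

Call a set of positive integers \emph{admissible} if it contains no $x<z$
with $z^2-x^2$ a square. Thus $\LH(r)$ is the least $N$ for which
$\{1,\ldots,N\}$ is not a union of $r$ admissible sets.

\begin{theorem}\label{thm:colour}
There are absolute constants $c,C>0$ such that, for all large $r$,
\[
 r^{c\log\log r}\le\LH(r)\le\exp\bigl((\log r)^C\bigr).
\]
\end{theorem}

For a nonempty finite set $\cS$ of primes, put
\[
 \Phi_N(\cS)=\Bigl\{\prod_{p\in\cS}p^{a_p}:0\le a_p<N\Bigr\},
\]
and let $h(N,\cS)$ be the largest density of an admissible subset of
$\Phi_N(\cS)$.

\begin{theorem}\label{thm:box}
There are absolute constants $c,C>0$ for which the following holds. For
every large $N$ there is a set $\cL$ of at most $\sqrt N$ primes, each at
most $e^{\sqrt N}$, such that
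\begin{equation}\label{eq:box-upper}
 h(N,\cS)\le\exp(-N^c)
\end{equation}
whenever $\cS$ contains $\cL$ and all primes up to $\sqrt N$. On the other
hand, $h(N,\cS)\ge\exp(-C|\cS|)$ for all $N$ and $\cS$.
\end{theorem}

In particular, after at most $\sqrt N$ of the first $N$ primes are replaced,
the extremal density lies between $\exp(-CN)$ and $\exp(-N^c)$. The proofs
are unconditional and use no zero-free region. We do not prove
\eqref{eq:box-upper} for the first $N$ primes without replacement. We also
obtain no information about the colour of the second leg.

\subsection{Notation}

We write $e(x)=e^{2\pi ix}$, and $\E$ denotes an expectation or a normalized
average. The norm of $\gamma\in\Z[i]$ is $\Nm\gamma$, and $c_q(n)$ is the
Ramanujan sum. Additive Haar measures on $\Z_p$ and $\Z_p[i]=\Z_p\otimes\Z[i]$
have mass one. The letter $g$ always denotes a homomorphism from $\Q_{>0}$
to the unit circle, and $\widehat\mu(g)=\sum_\varrho\mu(\varrho)g(\varrho)$.
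A \emph{leg ratio} is a quotient $x/z$ of a leg and the hypotenuse of an
integer right triangle.

On a finite abelian group, Fourier coefficients and norms are normalized by
the uniform probability measure. We put
$\Delta_hG(x)=G(x+h)\overline{G(x)}$ and $\|G\|_{\rm W}=\sum_\xi|\widehat
G(\xi)|$. An exponent written $O(1)$ is always absolute.

\section{Proof outline}

\subsection{Fourier transfer}
Let $L$ be large. We construct a \emph{signed} measure $\mu$ on leg ratios
composed of $L^{O(1)}$ primes. The real part of $\widehat\mu$ is at least
$-O(e^{-L})$ everywhere, and at least $L^{-O(1)}$ near the trivial character.
Section~\ref{sec:transfer} turns this into a density bound. It adapts the
transfer in \cite{X1}, which uses probability measures.

\subsection{Smooth triangles}
If $\gamma=u+iv$, $a=u-v$ and $b=u+v$ with $u>|v|>0$, then $ab/\Nm\gamma$ is
a leg ratio. We weight $a$, $b$ and $\gamma$ as products of many small random
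primes. These weights have density $X^{-\eps}$ among numbers of size $X$, so
all errors must save a power of $X$, as in the circle method for smooth
numbers \cite{Harper}.

The required Type~II estimate is Theorem~\ref{thm:typeII}. The reduction of
such sums to a $U^3$ norm is due to Frantzikinakis and Host \cite{FH}; see
also Green and Sawhney \cite{GS}. In place of the $U^3$ inverse theorem, we
pass from $U^3$ to $U^2$ with polynomial loss. This is a form of degree
lowering \cite{PP}, and it uses only the first steps of Gowers's argument
\cite{Gowers}.

\subsection{Auxiliary primes and signed weights}
The major arcs give an integral over triples of characters, one for each of
$a,b,\gamma$. Triples of unrelated characters contribute terms of
uncontrolled phase. We remove them with a few large primes, chosen at random
as in the Alon--Roichman theorem \cite{AR}. These primes form the set $\cL$.
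For the remaining triples, a signed congruence weight makes the singular
series nearly positive. This step is modelled on van der Corput
constructions in additive problems \cite{Slij,Green,FL}. In particular, Fan
and Lott \cite{FL} showed the importance of signed coefficients for square
differences.

\subsection{Reading guide}
Sections~\ref{sec:transfer} and~\ref{sec:typeII} are independent of the rest.
Section~\ref{sec:weights} defines the measure. Section~\ref{sec:expansion}
evaluates its transform, and Section~\ref{sec:positive} proves positivity.
Section~\ref{sec:main} completes the proofs.

\section{Fourier transfer}\label{sec:transfer}

\begin{proposition}\label{prop:transfer}
Let $K\ge L\ge1$, with $K$ an integer, and let $\cS_0$ be a set of at most
$K$ primes. Put $U=\{g:|g(p)-1|\le1/K\text{ for all }p\in\cS_0\}$. Suppose
that $\mu$ is a finitely supported real function on leg ratios composed of
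primes in $\cS_0$, and that
\[
 \Re\widehat\mu(g)\ge K^{-1}\mathbf 1_U(g)-Ke^{-L}\qquad\text{for all }g.
\]
Then $h(N,\cS)\ll K^2e^{-L}$ whenever $\cS\supseteq\cS_0$ and $N\ge4K^4$.
\end{proposition}

\begin{proof}
Let $\mathcal A\subseteq\Phi_N(\cS)$ be admissible, and put
$F(g)=\sum_{n\in\mathcal A}g(n)$. Integrate over the torus of characters of
the group generated by $\cS$. Admissibility gives $\int|F|^2\widehat\mu=0$,
so
\[
 \int_U|F|^2\le K^2e^{-L}|\mathcal A|.
\]
The function $\widehat\nu(g)=\prod_{p\in\cS_0}((1+g(p))/2)^{4K^3}$ is the
transform of a probability measure, and $|\widehat\nu|^2\le\mathbf
1_U+e^{-L}$. The convolution $\nu*\mathbf 1_{\mathcal A}$ has mass $|\mathcal
A|$. Its support has at most $(1+1/K)^K|\Phi_N(\cS)|$ points. Hence
\[
 \frac{|\mathcal A|^2}{e\,|\Phi_N(\cS)|}\le\int|F\widehat\nu|^2
 \le(K^2+1)e^{-L}|\mathcal A|.\qedhere
\]
\end{proof}

\section{A Type II estimate}\label{sec:typeII}

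Let $S\ge\max(2,\log X)$. Throughout this section $H:\Z[i]\to\C$ has, for
every $1\le A\le X^{1/10}$, a factorization
\begin{equation}\label{eq:factorable}
 H(w)=\sum_{\alpha\beta=w}H_1(\alpha)H_2(\beta),\qquad
 |H_1|\le\frac S{A^2}\mathbf 1_{0<|\alpha|\le A},\quad
 |H_2|\le\frac{SA^2}{X^2}\mathbf 1_{|\beta|\le X/A}.
\end{equation}
The case $A=1$ shows that $|H|\ll S^2X^{-2}\mathbf 1_{|w|\le X}$. Define
\[
 \Lambda(G_1,G_2)=\sum_wH(w)G_1(\Re w)G_2(\Im w).
\]

\begin{theorem}\label{thm:typeII}
There is an absolute $C_0\ge1$ with the following property. Suppose that
$S^{C_0}\le X$, that $G_1,G_2$ are supported in $[-X,X]$ with
$\sum|G_j|^2\le S^2X$, and that $|\Lambda(G_1,G_2)|\ge1/S$. Then for each
$j\in\{1,2\}$ there is a real $\xi$, within $S^{C_0}/X$ of a fraction with
denominator at most $S^{C_0}$, such that
\[
 \Bigl|\sum_nG_j(n)e(\xi n)\Bigr|\ge S^{-C_0}X.
\]
\end{theorem}

\subsection{Preliminaries}
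Write $x\gtrsim x'$ or $x'\lesssim x$ for $x\ge S^{-O(1)}x'$. Fix a prime
$10X<P<20X$. We regard the arguments of $\Lambda$ as functions on $\Z/P\Z$.
The characters of $\mathcal V=\Z[i]/(P)$ are $x\mapsto e(\Re(\phi x))$, with
$\phi\in P^{-1}\Z[i]/\Z[i]$.

Given $A$, put $B=X/A$. Let $\E_\alpha$ range over $0<|\alpha|\le A$, and let
$\E_\beta$ range over the square $|\Re\beta|,|\Im\beta|\le B$. If
$|\Lambda(G_1,G_2)|\gtrsim1$ and $G(w)=G_1(\Re w)G_2(\Im w)$, then
\eqref{eq:factorable} gives $1$-bounded $s_1,s_2$ with
\begin{equation}\label{eq:bilinear}
 |\E_\alpha\E_\beta\,s_1(\alpha)s_2(\beta)G(\alpha\beta)|\gtrsim1,
 \qquad\text{so}\qquad
 \E_{\alpha,\alpha'}|\E_\beta G(\alpha\beta)\overline{G(\alpha'\beta)}|\gtrsim1.
\end{equation}
These bounds do not depend on $A$. Each time we use them, we take $A$ to be a
new, sufficiently large power of $S$. Powers of $A$ are absorbed into
$\gtrsim$ only after that choice.

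We need two further facts. First, the large sieve shows that, for $|s|\le1$,
the $\phi\in\C/\Z[i]$ with $|\E_\beta s(\beta)e(\Re(\phi\beta))|\ge\delta$
are covered by $O(\delta^{-2})$ discs of radius $1/B$. Second, put
$m(\alpha)=A\gcd(\Re\alpha,\Im\alpha)/|\alpha|$. The integer
$\Re(\alpha\beta)$ takes any given value with probability $O(m(\alpha)/X)$.
Consequently
\begin{equation}\label{eq:sampling}
 \E_\beta|f(\Re(\alpha\beta))|^2\ll m(\alpha)\|f\|_2^2,\qquad
 \E_\alpha m(\alpha)\ll\log2A\ll S,
\end{equation}
and the same holds for $\Im$.

\begin{lemma}\label{lem:pure}
Let $G_1,G_2$ be $1$-bounded, with $|\Lambda(G_1,G_2)|\gtrsim1$. For
$j\in\{1,2\}$ there is a $1$-bounded $K$ on $\Z/P\Z$ such that
\[
 |\E K\overline{G_j}|\gtrsim1,\qquad
 \|\widehat K\|_\infty\le\|\widehat{G_j}\|_\infty,\qquad
 \|\Delta_nK\|_{\rm W}\lesssim1\quad\text{for all }n.
\]
\end{lemma}

\begin{proof}
\step1{Obtain a large $U^3$ norm}
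The number $\alpha'\bar\alpha$ is real or imaginary for a proportion
$O(1/A)$ of pairs. So \eqref{eq:bilinear} gives a pair, not of this kind,
whose inner average is $\gtrsim1$. The indicator of the square has Wiener
norm $O(\log^2X)$ on $\mathcal V$. Hence the average over all
$\beta\in\mathcal V$, twisted by some character, is $\gtrsim1$. The real and
imaginary parts of $\alpha\beta$ and $\alpha'\beta$ are four pairwise
independent linear forms modulo $P$. Absorb the character into two of the
functions. The generalized von Neumann inequality then gives
$\|G_j\|_{U^3}\gtrsim1$.

\step2{Construct $K$}
By \cite[Proposition~6.1]{Gowers} and the Balog--Szemer\'edi--Gowers theorem,
a $1$-bounded function with $U^3$ norm $\gtrsim1$ has the following property.
There is a graph $\Gamma=\{(h,\varphi(h)):h\in\mathcal H\}$ with
\[
 |\Gamma|\gtrsim P,\qquad|\Gamma-\Gamma|\lesssim P,\qquad
 |\widehat{\Delta_hG_j}(\varphi(h))|\gtrsim1\quad(h\in\mathcal H).
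\]
Put $K(x)=P^{-1}\sum_{h\in\mathcal H}\epsilon_hG_j(x+h)e(-\varphi(h)x)$.
Choose the unimodular $\epsilon_h$ so that all terms of $\E K\overline{G_j}$
are positive. The first two assertions follow.

Expand $\Delta_nK$ as a sum over $h,h'$, and group its terms by the value
$(d,\xi)$ of $(h-h',\varphi(h)-\varphi(h'))$. Each group is $P^{-1}e(-\xi x)$
times a convolution of $\Delta_{n+d}G_j$ with a $1$-bounded function. Such a
convolution has Wiener norm at most one. Thus
$\|\Delta_nK\|_{\rm W}\le|\Gamma-\Gamma|/P$.
\end{proof}

\subsection{From quadratic to linear frequencies}

\begin{lemma}\label{lem:lower}
Let $K_1,K_2$ be $1$-bounded, with $\|\Delta_nK_j\|_{\rm W}\lesssim1$ for all
$n$ and $j$. If $|\Lambda(K_1,K_2)|\gtrsim1$, then
$\|\widehat{K_1}\|_\infty\gtrsim1$.
\end{lemma}

\begin{proof}
Put $K(w)=K_1(\Re w)K_2(\Im w)$. The bounds in Steps~1 and~2 do not depend
on $A$.

\step1{Match frequencies}
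Square the average over $\beta$ in the first inequality of
\eqref{eq:bilinear}, with $s_2$ extended by zero. For $h$ ranging over the
doubled square, this gives
\[
 \E_h\E_\alpha|\E_\beta\,\Delta_hs_2(\beta)\,
 \Delta_{\alpha h}K(\alpha\beta)|\gtrsim1.
\]
The part of $\Delta_nK_j$ with Fourier coefficients below $\delta$ has
supremum $\lesssim1$ and squared $L^2$ norm $\lesssim\delta$. By
\eqref{eq:sampling}, it can be discarded for some $\delta\gtrsim1$. Expand
what remains in characters and apply the large sieve to $\Delta_hs_2$.

For a proportion $\gtrsim1$ of the $h$, we obtain a point
$\Psi\in\C/\Z[i]$, a set $\mathcal A_h$ of $\gtrsim A^2$ values of $\alpha$,
and frequencies $\phi(\alpha)$, all depending on $h$, such that
\begin{equation}\label{eq:match}
 |\widehat{\Delta_{\alpha h}K}(\phi(\alpha))|\gtrsim1,\qquad
 \alpha\phi(\alpha)=\Psi+O(1/B)\qquad(\alpha\in\mathcal A_h).
\end{equation}

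\step2{Count additive quadruples}
Fix such an $h$. For $x\in\mathcal V$ define a matrix $M_x$, with rows
indexed by $|\alpha'|\le A$, by
\[
 M_x(\alpha',\alpha'+\alpha)=\epsilon_\alpha\mathbf 1_{\mathcal A_h}(\alpha)\,
 e\bigl(-\Re(\phi(\alpha)(x+\alpha'h))\bigr).
\]
For suitable unimodular $\epsilon_\alpha$, the first part of
\eqref{eq:match} gives
\[
 \E_x\sum_{\alpha',\alpha''}\overline{K(x+\alpha'h)}\,M_x(\alpha',\alpha'')\,
 K(x+\alpha''h)\gtrsim A^4.
\]
So $\E_x\|M_x\|\gtrsim A^2$ and
$\E_x\operatorname{tr}(M_xM_x^*)^2\gtrsim A^8$. Expand the trace and average
over $x$. We find $\gtrsim A^6$ quadruples in $\mathcal A_h$ with
\[
 \alpha_1+\alpha_2=\alpha_3+\alpha_4,\qquad
 \phi(\alpha_1)+\phi(\alpha_2)=\phi(\alpha_3)+\phi(\alpha_4).
\]

\step3{Use one nondegenerate quadruple}
Put
$\omega=\alpha_1\alpha_2\alpha_3\alpha_4(\alpha_1^{-1}+\alpha_2^{-1}-\alpha_3^{-1}-\alpha_4^{-1})$.
On our quadruples, $\omega=(\alpha_1+\alpha_2)(\alpha_3\alpha_4-\alpha_1\alpha_2)$,
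and this vanishes for only $O(A^4)$ of them. Now choose $A$ so large that
some quadruple has $\omega\ne0$.

Multiply its frequency relation by $\alpha_1\alpha_2\alpha_3\alpha_4$. By
\eqref{eq:match}, $\omega\Psi=O(A^3/B)$. Hence
$\omega\alpha\phi(\alpha)=O(A^3/B)$ for every $\alpha\in\mathcal A_h$. Here
$0<|\omega\alpha|\ll A^4$, so $\omega\alpha$ is invertible modulo $P$. All the
$\phi(\alpha)$ therefore lie in a set of size $A^{O(1)}$ that does not depend
on $h$.

One pair $(\alpha,\phi)$ now occurs for $\gtrsim P^2$ values of $h$. Thus
\[
 1\lesssim\E_{n\in\mathcal V}|\widehat{\Delta_nK}(\phi)|^2
 =\sum_\xi|\widehat K(\xi+\phi)|^2|\widehat K(\xi)|^2
 \le\|\widehat K\|_\infty^2\le\|\widehat{K_1}\|_\infty^2.\qedhere
\]
\end{proof}

\subsection{Proof of the estimate}

\begin{proof}[Proof of Theorem~\ref{thm:typeII}]
The two arguments of $\Lambda$ play symmetric roles, so we take $j=2$. Write
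$e_\xi(n)=e(\xi n)$.

\step1{Replace $G_1$ by a character}
Write $\Lambda(f,G_2)=\E f\overline{G_1'}$. The dual function $G_1'$
satisfies $\|G_1'\|_\infty\lesssim1$ and
$\Lambda(G_1',G_2)=\|G_1'\|_2^2\gtrsim1$. The same operation in the second
argument gives a function bounded by $S^{O(1)}$ whose pairing with $G_1'$ is
$\gtrsim1$. After scaling, Lemma~\ref{lem:pure} applies to $G_1'$. It gives
$K_1$ with
\[
 |\Lambda(K_1,G_2)|\gtrsim1,\qquad
 \|\widehat{K_1}\|_\infty\lesssim\|\widehat{G_1'}\|_\infty.
\]
Next replace $G_2$ by the dual function of $K_1$, and apply
Lemma~\ref{lem:pure} with $j=2$. This gives $K_2$ with
$|\Lambda(K_1,K_2)|\gtrsim1$. By Lemma~\ref{lem:lower},
$\|\widehat{G_1'}\|_\infty\gtrsim1$. That is, $|\Lambda(e_\xi,G_2)|\gtrsim1$
for some $\xi$.

\step2{Locate $\xi$}
Step~1, with the arguments interchanged, gives $\xi'$ with
$|\Lambda(e_\xi,e_{\xi'})|\gtrsim1$. Put $\phi=\xi-i\xi'$. By
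\eqref{eq:bilinear} and the large sieve, $\gtrsim A^2$ values of $\alpha$
put $\alpha\phi$ in one disc of radius $1/B$. For large $A$ there are two such
values $\alpha\ne\alpha'$. With $q=\Nm(\alpha-\alpha')$, we get $q\lesssim1$
and $\|q\xi\|_{\R/\Z}\lesssim1/X$.

\step3{Return to $G_2$}
Apply the second inequality of \eqref{eq:bilinear} to $(e_\xi,G_2)$. By
\eqref{eq:sampling}, the pairs with $\alpha'/\alpha\in\R$ contribute
$\lesssim1/A$. For large $A$, some other pair therefore has inner average
$\gtrsim1$. The forms $\Im(\alpha\beta)$ and $\Im(\alpha'\beta)$ are
coordinates on $\mathcal V$. Expanding the indicator $I$ of the square gives
\[
 \sum_\phi|\widehat I(\phi)|\,|\widehat{G_2}(\xi_1)|\,|\widehat{G_2}(\xi_2)|\gtrsim1.
\]
Here $\phi\mapsto(\xi_1,\xi_2)$ is the bijection defined by requiring, for
all $\beta$, that
\[
 \xi_1\Im(\alpha\beta)-\xi_2\Im(\alpha'\beta)
 +\xi\,\Re((\alpha-\alpha')\beta)+\Re(\phi\beta)\in\Z.
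\]
The part of $\widehat I$ with $|\phi|>R/X$ has $\ell^2$ norm $O(R^{-1/2})$.
Hence some $\phi$ with $|\phi|\lesssim1/X$ has
$|\widehat{G_2}(\xi_1)|\gtrsim1$. Taking $\beta=q\overline{\alpha'}$ shows
that $\|q\,\Im(\alpha\overline{\alpha'})\xi_1\|_{\R/\Z}\lesssim1/X$, as
required.
\end{proof}

\section{Weighted smooth triangles}\label{sec:weights}

\subsection{Parameters}
Fix a large absolute integer $j_*$ and small absolute constants $\theta$ and
$\eta$. Then fix $\eps$, small in terms of $\eta$, and $C_1,C_2,C_3$, each
large in terms of the earlier choices. Implied constants may depend on these
choices, but the constant in $O(\theta)$ is absolute. For large $L$ put
\begin{gather*}
 P_0=L^{400},\quad W=\prod_{p\le P_0}p,\quad J=j_*+\lceil L/\theta\rceil,\quad
 Q_0=e^{L/\eta},\quad M=W^JQ_0,\\
 Q=M^{C_1},\quad Y_1=Q^{C_2},\quad Y_2=\exp((\log Y_1)^{10}),\quad
 k_1=\lceil C_3\log Q\rceil,\\
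 k=\lceil(\log Q)^{30}\rceil,\quad y=\lceil k^{1/\eps^2}\rceil,\quad X=y^k.
\end{gather*}
Then $y$ is at most a fixed power of $L$, and $P_0<y<2y<Q$.

Let $\cP$ be the set of primes $p\equiv1\pmod4$ in $(y,2y]$. Let $\Pi$
contain one generator of each of the $2|\cP|$ prime ideals above them.
Consider a product of $h\le2k$ independent uniform elements of $\cP$ or of
$\Pi$. It takes any given value with probability at most
\begin{equation}\label{eq:flat}
 h!/|\cP|^h\le y^{-h(1-2\eps^2)}.
\end{equation}

\subsection{Large values}
By a \emph{Hecke character} we mean a function
\[
 \psi(\gamma)=\psi_0(\gamma)(\gamma/|\gamma|)^\nu(\Nm\gamma)^{it}
\]
that is trivial on the units of $\Z[i]$. Here $\psi_0$ is a primitive
character modulo an ideal $\mathfrak q$, $\nu\in\Z$ and $t\in\R$. Its
\emph{size} is $\Nm\mathfrak q\,(1+|\nu|+|t|)$. Products of Hecke characters
are understood to be made primitive.

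\begin{lemma}\label{lem:large}
Let $Q\le V\le2X^{\sqrt\eps}$. Let $\mathcal F$ be a set of Hecke characters
of size at most $V$, in which any two with the same $(\psi_0,\nu)$ have
$|t-t'|\ge1$. Let $|s_\pi|\le1$ and $B(\psi)=\E_{\pi\in\Pi}s_\pi\psi(\pi)$.
Then
\[
 \sum_{\psi\in\mathcal F}\max(|B(\psi)|,y^{-\eta/2})^{k/2}\le V^\eta,\qquad
 \#\{\psi\in\mathcal F:|B(\psi)|\ge1/2\}\le V^\eta.
\]
\end{lemma}

\begin{proof}
Split into residue classes and compare each sum with an integral. This gives
\[
 \sum_{0<\Nm\gamma\le Y}\psi(\gamma)\overline{\psi'(\gamma)}
 \ll\frac{Y\,\mathbf 1_{(\psi_0,\nu)=(\psi_0',\nu')}}{1+|t-t'|}+V^{O(1)}\sqrt Y.
\]
Also $|\mathcal F|\le V^{O(1)}$. Let $h$ be least with $y^h\ge V^C$, for a
large absolute $C$, and take $Y=(2y)^h$. Duality and \eqref{eq:flat} give
\[
 \sum_{\psi\in\mathcal F}|B(\psi)|^{2h}\ll(\log V)\,2^hy^{2\eps^2h},
\]
and this sum is at most $V^{\eta/2}$ for large $L$. Both assertions follow,
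because $2h\le k/2$, $4^h\le V^{\eta/2}$ and $|\mathcal F|y^{-\eta k/4}\le1$.
\end{proof}

\subsection{Auxiliary primes}

\begin{lemma}\label{lem:aux}
There is a set $\cL$ of $k_1$ primes $\ell=\Nm\pi_\ell$ in $(Y_1,Y_2]$ with
the following properties.
\begin{enumerate}
\item[(i)] $\Re\,\E_{\ell\in\cL}\psi(\pi_\ell)\le1/2$ for every Hecke
character of size at most $Q^4$, except $\Nm^{it}$ with $|t|\le1/\log Q$.
\item[(ii)] Let $Q\le V\le X^{\sqrt\eps}$. If $\psi$ has size at most $V$ and
$|\E_{\pi\in\Pi}\psi(\pi)|\ge1/2$, then the primes of $\cL$ dividing
$\Nm\mathfrak q$ have product at most $(2V)^{4\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $k_1$ prime ideals of degree one independently, with norms in
$(Y_1,Y_2]$ and probabilities proportional to the reciprocal norm. These
reciprocals sum to $9\log\log Y_1+O(1)$. The norms drawn are distinct with
probability $1-o(1)$.

For $\psi$ as in (i), the usual bound $L(s,\psi)\ll\log Q$ holds for real
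$s>1$; see \cite[Chapter~5]{IK}. Therefore
\[
 \Re\sum_{Y_1<\Nm\pi\le Y_2}\frac{\psi(\pi)}{\Nm\pi}
 \le\log\Bigl|L\Bigl(1+\frac1{\log Y_2},\psi\Bigr)\Bigr|+\log\log Y_1+O(1)
 \le2\log\log Y_1+O(1).
\]
So one draw has $\E\,\Re\psi\le1/4$. It suffices to test
$Q^{O(1)}\log Y_2$ characters, with $t$ on a grid of spacing
$1/(10\log Y_2)$. Hoeffding's inequality gives (i) with probability $1-o(1)$.

For (ii), let $V$ be a power of two. By Lemma~\ref{lem:large}, at most
$V^\eta$ ideals $\mathfrak q$ occur. For each of them, the square root of the
product in question has expectation at most
$(1+O(Y_1^{-1/2}\log V))^{k_1}\le2$. By Markov's inequality, some product
exceeds $V^{4\eta}$ with probability at most $2V^{-\eta}$. These
probabilities sum to $o(1)$.
\end{proof}

Fix such a set and put $D=\prod_{\ell\in\cL}\ell$. Then
\begin{equation}\label{eq:Dsize}
 \log(MD)\ll(\log Q)^{11}.
\end{equation}
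In particular, $MD$ is smaller than any fixed positive power of $e^k$.

\subsection{The measure}
Define random $a,b\in\Z$ and $\gamma=u+iv\in\Z[i]$ as follows. Start with
$a$ and $b$ each a product of $k$ uniform elements of $\cP$. Start with
$\gamma$ a uniform unit times a product of $2k$ uniform elements of $\Pi$.
Then leave each $\ell\in\cL$ unused with probability $2/3$. Otherwise perform
one of four operations, each with probability $1/12$: multiply $a$ by $\ell$,
$b$ by $\ell$, $\gamma$ by $\pi_\ell$, or $\gamma$ by $\bar\pi_\ell$. All
choices are independent. We call the choices made on $\cL$ the
\emph{configuration}.

Fix a smooth probability density $\varphi$ supported in $[-1,1]$, and put
\[
 \Theta_{\infty,j}(\gamma)=2\pi2^j\varphi(2^j\arg\gamma).
\]
Put $\Theta_{p,0}=1$. For $n\ge1$, let $\Theta_{p,n}$ be the multiple of
$\mathbf 1_{p\nmid u,\ p^n\mid v}$ whose mean on $\Z_p[i]^\times$ is
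$(1-1/p)^2$. Thus $\Theta_{p,n}\le p^n$. An \emph{elementary weight} is a
product
\[
 \Theta=\Theta_{\infty,j}\prod_p\Theta_{p,\ord_pm},\qquad
 j_*\le j\le J,\quad W\mid m,\quad m\le M.
\]
Our signed weight is
\begin{equation}\label{eq:signed}
 \Theta^*=\Bigl(\sum_{j=j_*}^J\theta(1-\theta)^{j-j_*}\Theta_{\infty,j}
 \prod_{p\le P_0}\Theta_{p,j}\Bigr)
 \sum_{\substack{d\le Q_0\\(d,W)=1}}d^{-1/200}
 \prod_{p^n\|d}(\Theta_{p,n}-\Theta_{p,n-1}).
\end{equation}
It is a combination of elementary weights whose coefficients have absolute
sum at most $M^2$. We therefore call a quantity \emph{negligible} if it is
$O(M^{-3})$. Define
\[
 \Sigma_\Theta(g)=\E\bigl[ab\,\Theta(\gamma)\,g(ab/\Nm\gamma)\,
 \mathbf 1_{a=u-v,\ b=u+v}\bigr].
\]

We always have $X\le a,b,|\gamma|\le X^{1+\eps^2}$. By \eqref{eq:flat}, the
terms with $v=0$ contribute $O(X^{-1/2})$ to $\Sigma_{\Theta^*}$. In every
other term, $ab/\Nm\gamma$ is a leg ratio. These terms define a real measure
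$\mu$ on leg ratios composed of primes in $\cP\cup\cL$, and
\begin{equation}\label{eq:mu}
 \widehat\mu(g)=\Sigma_{\Theta^*}(g)+O(e^{-L}).
\end{equation}

\section{The character expansion}\label{sec:expansion}

Fix $g$ and an elementary weight $\Theta$. Until the last step of this
section we also condition on the configuration, so that $a$, $b$ and $\gamma$
are independent.

\subsection{Major arcs}
Put $Q_1=X^{C_0\eps}$, $T=Q_1^{10}$ and $\kappa(x)=\max(1-|x|,0)$. Define
\[
 \mathcal K(a,n)=T\kappa\Bigl(T\log\frac an\Bigr)\sum_{q\le Q_1}c_q(n-a).
\]

\begin{lemma}\label{lem:major}
Up to a negligible error, $\Sigma_\Theta(g)$ equals
\begin{equation}\label{eq:major}
 \E\bigl[\Theta(\gamma)\,g(ab/\Nm\gamma)\,\mathcal K(a,u-v)\,\mathcal K(b,u+v)\bigr].
\end{equation}
\end{lemma}

\begin{proof}
\step1{Verify the factorization hypothesis}
Expand $\Theta$ in functions $\varrho(\gamma)$, each a character modulo $m$
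times a power of $\gamma/|\gamma|$. The coefficients have absolute sum
$M^{O(1)}$. For each $\varrho$ put
\[
 H(w)=\E\bigl[\overline{g(\Nm\gamma)}\varrho(\gamma)\mathbf 1_{(1+i)\gamma=w}\bigr],\quad
 F(n)=n\,g(n)\,\mathbb P(a=n),\quad F'(n)=n\,g(n)\,\mathbb P(b=n).
\]
Since $(1+i)\gamma=(u-v)+i(u+v)$, the corresponding part of $\Sigma_\Theta$
is $\Lambda(F,F')$.

Take $X_1=X^{1+2\eps^2}$ and $S=X^\eps$. Given $A\le X_1^{1/10}$, let
$\alpha$ be the product of the first $h$ factors from $\Pi$, where $h$ is
greatest with $(2y)^h\le A^2$. By \eqref{eq:flat}, this gives
\eqref{eq:factorable} with $X_1$ in place of $X$. Also
$|F|,|F'|\le X^{5\eps^2}$.

\step2{Replace $F$ and $F'$}
For $x\in[0,1)$, partition $\R_{>0}$ into the intervals
$[e^{(l+x)/T},e^{(l+1+x)/T})$, $l\in\Z$. Let $I(n)$ be the one containing
$n$, and put
\[
 F^\sharp(n)=\sum_{n'\in I(n)}\frac T{n'}F(n')\sum_{q\le Q_1}c_q(n-n').
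\]
The large sieve on each interval gives $\sum|F^\sharp|^2\ll\sum|F|^2$.

Let $\xi$ be within $Q_1/X_1$ of a fraction $\xi_0$ with denominator at most
$Q_1$. On each relevant interval $I$, the function $e((\xi-\xi_0)n)$ is
constant up to $O(Q_1/T)$. Moreover $T|I|/n'=1+O(1/T)$ for $n'\in I$, and
\[
 \sum_{n\in I}e(\xi_0n)\sum_{q\le Q_1}c_q(n-n')=|I|e(\xi_0n')+O(Q_1^4).
\]
Hence $|\sum_n(F-F^\sharp)(n)e(\xi n)|<X_1/Q_1$. By
Theorem~\ref{thm:typeII}, replacing $F$ by $F^\sharp$ changes $\Lambda$ by
less than $1/S$. Replace $F'$ in the same way, with an independent $x$.
Averaging over the two shifts gives \eqref{eq:major}.
\end{proof}

\subsection{Local factors}
A \emph{datum} $\chi$ consists of primitive Dirichlet characters
$\chi_1,\chi_2$, real numbers $t_1,t_2$, and a Hecke character
\[
 \psi(\gamma)=\psi_0(\gamma)(\gamma/|\gamma|)^\nu(\Nm\gamma)^{-i(t_1+t_2)/2}.
\]
The measure $d\chi$ is counting measure in $\chi_1,\chi_2,\psi_0,\nu$ times
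$dt_1dt_2/4\pi^2$. The $p$-components $\chi_{1,p},\chi_{2,p},\psi_p$ are
characters of $\Z_p^\times,\Z_p^\times,\Z_p[i]^\times$. Let $f_p$ be the least
$f\ge0$ such that all three are trivial on the units congruent to $1$ modulo
$p^f$. Put
\[
 \ff_\infty=1+|\nu|+|t_1|+|t_2|,\qquad\ff=\ff_\infty\prod_pp^{f_p}.
\]

For $r=1,2$, let $\psi_r$ be the Hecke character that induces
$\chi_r(\Nm\gamma)(\Nm\gamma)^{it_r}$. It determines $\chi_r$ up to
multiplication by the nontrivial character $\chi_{-4}$ modulo $4$. Define
\[
 B_r=\E_{p\in\cP}\,g(p)\chi_r(p)p^{it_r}\quad(r=1,2),\qquad
 B_3=\E_{\pi\in\Pi}\,\overline{g(\Nm\pi)}\psi(\pi).
\]
Put $\rho_r=\max(|B_r|,y^{-\eta/2})$ and $\rho=\rho_1\rho_2\rho_3^2$. The
characters $\psi_1,\psi_2,\psi,\psi_1\bar\psi_2,\psi_1\psi$ all have size at
most $\ff^2$. Three applications of Lemma~\ref{lem:large} give
\begin{equation}\label{eq:count}
 \int_{\ff\le V}\rho^{k/2}\,d\chi\ll V^{6\eta}\qquad
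 (Q\le V\le X^{\sqrt\eps/2}).
\end{equation}

To obtain an Euler product, we make the numbers of prime factors variable and
recover them by Cauchy's formula. Let $\omega_\chi$ be the product of the
three complex measures
\[
 \frac{h!\,e^{hB_rz_r}}{(hz_r)^h}\,\frac{dz_r}{2\pi iz_r}
 \quad\text{on }|z_r|=1/\rho_r,
\]
where $h=k,k,2k$ for $r=1,2,3$. Since $|B_rz_r|\le1$, Stirling's formula and
the bound $\int_0^{2\pi}e^{h\cos x}dx\ll e^h/\sqrt h$ give
\begin{equation}\label{eq:omega}
 \int d\omega_\chi=(B_1B_2B_3^2)^k,\qquad\|\omega_\chi\|\ll\rho^k,
\end{equation}
with an absolute constant.

For $r=1,2$ put $\zeta_r(p)=g(p)p^{it_r}\prod_{p'\ne p}\chi_{r,p'}(p)$.
Define a function on $\Z_p$ by
\[
 F_{r,p}(p^nx)=\frac{p^n}{1-1/p}\,w_{r,p}(n)\,\zeta_r(p)^n\,
 \overline{\chi_{r,p}(x)}\qquad(n\ge0,\ x\in\Z_p^\times).
\]
For $p\notin\cP$, the function $w_{r,p}$ is the indicator of the exponent of
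$p$ in $a$ or $b$, which the configuration determines. For $p\in\cP$,
\[
 w_{r,p}(n)=\exp\bigl(-\lambda_rg(p)\chi_r(p)p^{it_r}\bigr)\frac{\lambda_r^n}{n!},
 \qquad\lambda_r=\frac{kz_r}{|\cP|},\qquad|\lambda_r|\le p^{-1+\eta}.
\]
Define $H_p$ on $\Z_p[i]$ as the product of the analogous functions over the
Gaussian primes $\pi\mid p$. In them, $\pi$ is the uniformizer and $\Nm\pi$
is the size of the residue field, while $\overline{g(\Nm\pi)}$, $\psi$ and
$z_3$ replace $g(p)$, $\chi_r(\cdot)(\cdot)^{it_r}$ and $z_r$.

Let $E_n$ be averaging over cosets of $p^n\Z_p$, with $E_{-1}=0$. Then
$\partial_n=E_n-E_{n-1}$ is convolution with $c_{p^n}$. Put
\[
 \sigma_p^{n_1,n_2}=\int_{\Z_p[i]}\partial_{n_1}F_{1,p}(u-v)\,
 \partial_{n_2}F_{2,p}(u+v)\,H_p(\gamma)\,\Theta_{p,\ord_pm}(\gamma)\,d\gamma.
\]
The sum $\sigma_p=\sum\sigma_p^{n_1,n_2}$ is the same integral without the
operators $\partial$. Finally, put
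\[
 \sigma_\infty=\int2^j\varphi(2^j\vartheta)(\cos\vartheta-\sin\vartheta)^{-it_1}
 (\cos\vartheta+\sin\vartheta)^{-it_2}e^{-i\nu\vartheta}\,d\vartheta.
\]

\begin{lemma}\label{lem:identity}
With $\widehat\kappa(t)=(2\sin(t/2)/t)^2$, the expectation \eqref{eq:major}
equals
\begin{equation}\label{eq:expansion}
 \iint\widehat\kappa\Bigl(\frac{t_1}T\Bigr)\widehat\kappa\Bigl(\frac{t_2}T\Bigr)
 \sigma_\infty\sum_{q_1,q_2\le Q_1}\prod_p\sigma_p^{\ord_pq_1,\ord_pq_2}
 \,d\omega_\chi\,d\chi.
\end{equation}
Only data with $\prod_pp^{f_p}\mid q_1q_2m$ contribute.
\end{lemma}

\begin{proof}
Use $T\kappa(T\log x)=\frac1{2\pi}\int\widehat\kappa(t/T)x^{it}dt$ in both
kernels. Then use the Fourier series
\[
 \Theta_{\infty,j}(\gamma)(u-v)^{-it_1}(u+v)^{-it_2}
 =|\gamma|^{-i(t_1+t_2)}\sum_\nu\sigma_\infty\,(\gamma/|\gamma|)^\nu.
\]
For fixed $q_1,q_2$, the remaining factor is a product of locally constant
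functions at the primes $p\mid q_1q_2m$. For fixed valuations of
$a,b,\gamma$, expand it in characters of their unit parts. This is a finite
sum, and
\[
 g(a)a^{it_1}\prod_p\chi_{1,p}(a/p^{\ord_pa})=\prod_p\zeta_1(p)^{\ord_pa}.
\]
The same applies to $b$ and $\gamma$. Averaging over the unit in $\gamma$
removes those $\psi$ that are nontrivial on units.

Each term is now a product of functions of single prime exponents. An
expectation over $k$ uniform elements of $\cP$ is $k!/k^k$ times the
coefficient of $z_r^k$ in the sum over all exponent vectors $(n_p)$ with
weights $\prod_p\lambda_r^{n_p}/n_p!$. That sum factors over the primes. The
exponential factors in the $w_{r,p}$ have product $e^{-kB_rz_r}$. Cauchy's
formula in $z_1,z_2,z_3$ gives \eqref{eq:expansion}.
\end{proof}

Put $\sigma_p^*=\sum_{n_1,n_2}p^{\eta(n_1+n_2)}|\sigma_p^{n_1,n_2}|$. Call
$\chi$ \emph{diagonal at $p$} if $\chi_{1,p}=\chi_{2,p}$ and
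$\psi_p=\bar\chi_{1,p}\circ\Nm$. For $\ell\in\cL$ put
$\zeta_3(\ell)=\overline{g(\ell)}\psi(\pi_\ell)$ and
$\zeta_4(\ell)=\overline{g(\ell)}\psi(\bar\pi_\ell)$.

\begin{lemma}\label{lem:local}
The following bounds hold on the support of $\omega_\chi$.
\begin{enumerate}
\item[(i)] $\sigma_p^*\ll p^{2\ord_p(mD)-f_p/100}$ for every $p$.
\item[(ii)] If $p\nmid mD$ and $f_p=0$, then $\sigma_p^{0,0}=1$ and
$\sigma_p^*=1+O(p^{-3/2})$.
\item[(iii)] Let $\ell\in\cL$. Always
$\sigma_\ell\ll\ell^{1-f_\ell/200}$. If $\chi$ is diagonal at $\ell$, then
$\sigma_\ell\ll\ell^{-f_\ell/100}$. If $f_\ell=0$, then
$\sigma_\ell=\zeta+O(1/\ell)$, where $\zeta$ is
$1,\zeta_1(\ell),\ldots,\zeta_4(\ell)$ according to the use of $\ell$.
\item[(iv)] $\sigma_\infty\ll M^{O(1)}\ff_\infty^{-1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f=f_p$, and in this proof put $a=u-v$ and $b=u+v$.

\step1{Bound the integrand}
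Suppose that $p\notin\cL$. Then $|F_{r,p}(x)|\ll|x|_p^{-\eta}$ and
$|H_p(\gamma)|\ll|\Nm\gamma|_p^{-\eta}$. Let $x$ have valuation $l$. If
$\chi_{r,p}$ has conductor $p^{f'}>1$, then $\partial_nF_{r,p}(x)$ is
$F_{r,p}(x)$ for $n=l+f'$ and zero otherwise. If $\chi_{r,p}$ is trivial, it
is $O(p^{\eta l})$ for $n\le l+1$ and zero otherwise. Hence
\begin{equation}\label{eq:majorant}
 \sum_np^{\eta n}|\partial_nF_{r,p}(x)|\ll p^{\eta(f+1)}|x|_p^{-3\eta}.
\end{equation}
For $p\in\cL$, one of the three functions carries at most one more factor
$p$. Also $\int|ab\Nm\gamma|_p^{-6\eta}d\gamma\ll1$. By Cauchy--Schwarz, a
set of $\gamma$ of measure $\delta$ contributes
\begin{equation}\label{eq:small-set}
 \ll p^{\ord_p(mD)+2\eta(f+1)}\delta^{1/2}
\end{equation}
to $\sigma_p^*$. Taking $\delta=1$ proves (i) when $p\mid mD$ and
$f\le2\ord_p(mD)$.

\step2{Treat $f\ge2$}
We may assume that $f>2\ord_pm$. Put $s=\lceil f/10\rceil$. The set where
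$p^s\mid ab\Nm\gamma$ has measure $O(p^{-s/4})$. Off this set, replace
$\gamma$ by $\gamma+p^{f-s}\xi$, with $\xi=\xi_1+i\xi_2\in\Z_p[i]$. The weight
is unchanged. Each of $a,b,\gamma$ is multiplied by a unit congruent to $1$
modulo $p^{\lceil f/2\rceil}$, and on such units the characters are additive.
So the integrand is multiplied by an additive character of conductor $p^s$,
evaluated at
\[
 c_1\frac{\xi_1-\xi_2}a+c_2\frac{\xi_1+\xi_2}b+\Re\frac{c\,\xi}\gamma.
\]
Here $c_1,c_2\in\Z_p$ and $c\in\Z_p[i]$ are not all divisible by $p$.

The average over $\xi$ vanishes unless this expression always lies in
$p^s\Z_p$. In that case, taking $\xi=1\mp i$ gives
\[
 2c_1\Nm\gamma+a\,\Re(c(1-i)\bar\gamma)\equiv
 2c_2\Nm\gamma+b\,\Re(c(1+i)\bar\gamma)\equiv0\pmod{p^s}.
\]
The forms $\Nm\gamma,au,av$ are a basis of the binary quadratic forms over
$\Z[1/2]$, and so are $\Nm\gamma,bu,bv$. Thus one of the two displayed forms
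has content a unit, up to a bounded power of $2$. Its zeros modulo $p^s$ have
measure $O(p^{-s/4})$. Now (i) follows from \eqref{eq:small-set}, with
$\delta^{1/2}\ll p^{-f/80}$.

\step3{Treat $f=1$ and $p\nmid mD$}
Here $p$ is odd. The set where $p\mid ab\Nm\gamma$ has measure $O(1/p)$. The
rest contributes $O(p^{4\eta-2})$ times the modulus of
\[
 \sum_{\gamma\bmod p}\chi_{1,p}(a)\chi_{2,p}(b)\psi_p(\gamma).
\]
For fixed $v\ne0$ put $x=u/v$. The sum over $u$ is, up to a unimodular
factor, the sum of a nontrivial Dirichlet character of $\mathbb F_p[Y]$
modulo $Y^4-1$ over the polynomials $Y+x$. By Weil's theorem it is at most
$3\sqrt p$ in modulus \cite{Rosen}. This gives (i) in this case.

\step4{Treat $f=0$ and $p\nmid mD$}
The three functions have mean one, so $\sigma_p^{0,0}=1$. If exactly one of
$n_1,n_2$ is positive, we may replace $H_p$ by $H_p-1$. Put $G(x)=p^{-1+2\eta}$
for units and $G(x)=|x|_p^{-4\eta}$ otherwise. The part of
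\eqref{eq:majorant} with $n\ge1$ is $O(G(x))$, and
$H_p(\gamma)-1\ll G(\Nm\gamma)$.

Thus $\sigma_p^*-1$ is bounded by integrals of products of at least two of
$G(a)$, $G(b)$ and $G(\Nm\gamma)$. If $p$ divides two of $a,b,\Nm\gamma$,
then it divides $\gamma$. Each integral is therefore $O(p^{-2+16\eta})$. This
proves (ii) and completes (i).

\step5{Treat the auxiliary primes}
One of the three functions has $L^1$ norm one, and the other two are at most
$1+O(1/\ell)$ in modulus. So $\sigma_\ell\ll1$. The geometric mean of this
bound and (i) is the first assertion of (iii). The case $f=0$ is a direct
evaluation.

Suppose that $\chi$ is diagonal at $\ell$ and that $f\ge1$. If $\ell$ is
unused, Steps~1--3 apply without the extra factor $\ell$. If it is used, the
integrand is a multiple of $\bar\chi_{1,\ell}$ of the unit part of
$ab/\Nm\gamma$. It is supported where $v/u$ is at distance $1/\ell$ from a
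simple zero or pole of this function. There the unit part is uniformly
distributed, so $\sigma_\ell=0$.

\step6{Treat the real factor}
The derivatives of $\log(\cos\vartheta\pm\sin\vartheta)$ are
$\pm1-2\vartheta\pm2\vartheta^2+O(\vartheta^3)$. Together with $1$, they span
the polynomials modulo $\vartheta^3$. Since $j_*$ is large, one of the first
three derivatives of the phase is $\gg|\nu|+|t_1|+|t_2|$ throughout
$|\vartheta|\le2^{-j_*}$. All of them are $O(\ff_\infty)$. Van der Corput's
lemma, or integration by parts in the case of the first derivative,
gives (iv).
\end{proof}

\subsection{Removing large conductors}
Define
\[
 \mathcal E(\chi)=\prod_{\ell\in\cL}\Bigl(\frac23+\frac1{12}\sum_{r=1}^4\zeta_r(\ell)\Bigr),
 \qquad\Omega=\{\chi:\ff\le Q,\ |\mathcal E(\chi)|\ge1/Y_1\}.
\]

\begin{proposition}\label{prop:expansion}
Without conditioning on the configuration, and up to a negligible error,
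\[
 \Sigma_\Theta(g)=\int_\Omega\mathcal E(\chi)\int\sigma_\infty
 \prod_{p\notin\cL}\sigma_p\,d\omega_\chi\,d\chi.
\]
\end{proposition}

\begin{proof}
\step1{Complete the Euler product}
By Lemma~\ref{lem:local},
\begin{equation}\label{eq:crude}
 |\sigma_\infty|\prod_p\sigma_p^*\ll(MD)^{O(1)}\ff^{-1/200}.
\end{equation}
With $R=1+|t_1|+|t_2|$, Parseval's identity gives
$\sum_\nu(1+\nu^2/R^2)|\sigma_\infty|^2\le M^{O(1)}$. Hence
$\sum_\nu\ff_\infty^{1/8}|\sigma_\infty|\ll M^{O(1)}R^{3/4}$. Only
$Q_1^{O(1)}$ triples $(\chi_1,\chi_2,\psi_0)$ occur in \eqref{eq:expansion}.
So that expression converges absolutely, and its part with $\ff>Q_2$ is
negligible for some $Q_2=Q_1^{O(1)}\le X^{\sqrt\eps/2}$.

In the remaining part, extend the sums over $q_1,q_2$ to infinity and replace
$\widehat\kappa$ by $1$. The change in the integrand is
$O(Q_1^{-\eta}+(\ff/T)^\eta)$ times the left side of \eqref{eq:crude}. By
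\eqref{eq:count} and \eqref{eq:omega}, the total change is
$\ll(MD)^{O(1)}Q^{6\eta}Q_1^{-\eta}$, which is negligible. We are left with
\[
 \int_{\ff\le Q_2}\int\sigma_\infty\prod_p\sigma_p\,d\omega_\chi\,d\chi.
\]

\step2{Discard $Q<\ff\le Q_2$}
The data with some $|B_r|\le0.99$ contribute
$\ll0.99^{k/2}(MD)^{O(1)}Q^{6\eta}$. This is negligible by \eqref{eq:Dsize}.

For the other data, each function averaged in $B_1,B_2,B_3$ is within
$\sqrt{0.02}$ of a unimodular constant in $L^2(\Pi)$. Thus
$\psi_1\bar\psi_2$ and $\psi_1\psi$ have means of modulus at least $1/2$ on
$\Pi$. (Making them primitive affects only $O(\log X)=o(|\Pi|)$ primes.) If
$\chi$ is not diagonal at $\ell$, one of these two characters is ramified
above $\ell$. By Lemma~\ref{lem:aux}(ii), all such $\ell$ have product
$O(\ff^{16\eta})$. Lemma~\ref{lem:local} now gives
\[
 \sigma_\infty\prod_p\sigma_p\ll M^{O(1)}\ff^{16\eta-1/300},
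\]
with no power of $D$. By \eqref{eq:count}, these data contribute
$\ll M^{O(1)}Q^{-1/400}$. This is negligible when $C_1$ is large.

\step3{Average over the configuration}
If $\ff\le Q$, then $f_\ell=0$ for all $\ell\in\cL$. The mean of
$\prod_{\ell\in\cL}\sigma_\ell$ is then $\mathcal E(\chi)+O(k_1/Y_1)$. The
other factors do not depend on the configuration, and their absolute integral
is $Q^{O(1)}$. For large $C_2$, both the error term and the data outside
$\Omega$ are negligible.
\end{proof}

\section{Positivity}\label{sec:positive}

Let $\mathfrak S$ be the linear combination of the products
$\sigma_\infty\prod_{p\notin\cL}\sigma_p$ prescribed by \eqref{eq:signed}. By
\eqref{eq:mu} and Proposition~\ref{prop:expansion},
\begin{equation}\label{eq:final-expansion}
 \widehat\mu(g)=\int_\Omega\mathcal E(\chi)\int\mathfrak S\,d\omega_\chi\,d\chi+O(e^{-L}).
\end{equation}
Write $t_1=t+\tau$ and $t_2=t-\tau$. Call $\chi$ \emph{diagonal} if it is
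diagonal at every prime, $\nu=0$, and $|\tau|\le1/\log Q$.

\subsection{Reduction to diagonal data}

\begin{lemma}\label{lem:diagonal}
The set $\Omega$ has measure $O(1)$, and $\mathfrak S=0$ for every
nondiagonal $\chi\in\Omega$.
\end{lemma}

\begin{proof}
For an absolute $c>0$ we have
$|\mathcal E(\chi)|\le\exp(-c\sum_\ell\sum_r|1-\zeta_r(\ell)|^2)$. Since $C_3$
is large in terms of $C_2$, every $\chi\in\Omega$ satisfies
\[
 \E_{\ell\in\cL}\sum_{r=1}^4|1-\zeta_r(\ell)|^2\le1/100.
\]
Now $\zeta_1\bar\zeta_2=\psi_1\bar\psi_2(\pi_\ell)$ and
$\zeta_1\zeta_3=\psi_1\psi(\pi_\ell)$. By Lemma~\ref{lem:aux}(i), both
characters have the form $\Nm^{is}$ with $|s|\le1/\log Q$. So $\chi$ is
diagonal, except that $\chi_2$ may be $\chi_1\chi_{-4}$. In that case
$\gamma\mapsto-\gamma$ changes the sign of the integrand of $\sigma_2$, and
$\sigma_2=0$.

For $\chi,\chi'\in\Omega$, the same argument applies to
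$\psi_1\overline{\psi_1'}$. Thus $\Omega$ involves at most two characters
$\chi_1$ and a bounded range of $t_1$.
\end{proof}

\subsection{The singular series}

\begin{lemma}\label{lem:singular}
For diagonal $\chi$ there is $\mathfrak s\in(0,1]$, independent of
$z_1,z_2,z_3$, such that
\[
 \mathfrak S=\mathfrak s\,(1+O(\theta))+O(e^{-L}).
\]
If $\chi_1=1$ and $|t|\le1$, then $\mathfrak s=1$.
\end{lemma}

\begin{proof}
Let $p^{f(p)}$ be the conductor of $\chi_{1,p}$. Let $\sigma_{p,n}$ be the
local factor formed with $\Theta_{p,n}$.

\step1{Evaluate the local factors}
For $n\ge1$, the numbers $u\pm v$ and $\gamma$ are units on the support of
$\Theta_{p,n}$. Hence
\[
 \sigma_{p,n}=\varkappa_p\,\E_{s\in p^n\Z_p}\,
 \bar\chi_{1,p}\Bigl(\frac{1-s^2}{1+s^2}\Bigr).
\]
Here $\varkappa_p=1+O(p^{-1+\eta})$ does not depend on $n$, and
$\varkappa_p=1$ for $p\notin\cP$. The average is $1$ if $f(p)\le2n$.
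Otherwise use the $p$-adic logarithm. It sends $(1-s^2)/(1+s^2)$ to $-2s'^2$,
where $s\mapsto s'=s+s^5/6+\cdots$ preserves the measure on $p^n\Z_p$. (For
$p=2$ we have $n\ge j_*$.) The average is then a quadratic Gauss sum, and it
is $O(p^{n-f(p)/2})$ with an absolute constant.

\step2{Sum over $j$}
Let $e_j=\sigma_\infty\prod_{p\le P_0}\sigma_{p,j}$, where $\sigma_\infty$ is
formed with $\Theta_{\infty,j}$. Every factor has modulus at most one. With
$\vartheta=2^{-j}x$,
\[
 \sigma_\infty=\int\varphi(x)(\cos2\vartheta)^{-it}
 \Bigl(\frac{\cos\vartheta+\sin\vartheta}{\cos\vartheta-\sin\vartheta}\Bigr)^{i\tau}dx.
\]
This is $1+O(|t|4^{-j}+2^{-j})$. By the second derivative test, it is also
$O(2^j|t|^{-1/2})$.

Let $j_0\ge j_*$ be least such that $4^{j_0}\ge|t|$ and $2j_0\ge f(p)$ for
all $p\le P_0$. The preceding bounds give
\[
 e_j=\mathbf 1_{j\ge j_0}+O(2^{-|j-j_0|})\qquad(j\ge j_*),
\]
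with an absolute constant. Extending the sum past $J$ costs at most $e^{-L}$,
so
\begin{equation}\label{eq:small-primes}
 \sum_{j=j_*}^J\theta(1-\theta)^{j-j_*}e_j
 =(1-\theta)^{j_0-j_*}(1+O(\theta))+O(e^{-L}).
\end{equation}

\step3{Sum over $d$}
In this step $p>P_0$ and $p\notin\cL$. Put $\sigma_{p,-1}=0$. The remaining
factor of $\mathfrak S$ is the truncation to $d\le Q_0$ of the Euler product
with factors
\[
 T_p=\sum_{n\ge0}p^{-n/200}(\sigma_{p,n}-\sigma_{p,n-1})
 =(1-p^{-1/200})\sum_{n\ge0}p^{-n/200}\sigma_{p,n}.
\]
Put $T_p^*=\sum_np^{n(\eta-1/200)}|\sigma_{p,n}-\sigma_{p,n-1}|$.

If $f(p)=0$, then Lemma~\ref{lem:local}(ii) and Step~1 show that $T_p$ and
$T_p^*$ are both $1+O(p^{-1-1/400})$. If $f(p)\ge1$, then
$\sigma_{p,0}\ll p^{-f(p)/100}$ by Lemma~\ref{lem:local}(i). With
$n_p=\lceil f(p)/2\rceil$, Step~1 then gives
\[
 T_p=p^{-n_p/200}(1+O(p^{-1/200})),\qquad T_p^*\le1.
\]
Thus the truncation error is at most $Q_0^{-\eta}\prod T_p^*\ll e^{-L}$.

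Put $\mathfrak s'=\prod p^{-n_p/200}$. If at most $L$ of our primes have
$f(p)\ge1$, then $\prod T_p=\mathfrak s'(1+o(1))$, since
$LP_0^{-1/200}=1/L$. Otherwise both $\prod T_p$ and $\mathfrak s'$ are
$O(e^{-L})$. Multiply by \eqref{eq:small-primes} and take
$\mathfrak s=(1-\theta)^{j_0-j_*}\mathfrak s'$.
\end{proof}

\subsection{The lower bound for the transform}

\begin{proposition}\label{prop:positive}
For large $L$, the measure $\mu$ satisfies the hypothesis of
Proposition~\ref{prop:transfer} with $\cS_0=\cP\cup\cL$ and $K=y$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:diagonal} and~\ref{lem:singular} and by \eqref{eq:omega},
we may restrict \eqref{eq:final-expansion} to diagonal data with
$\rho^k\ge e^{-L}$. The cost is $O(e^{-L})$. For these data,
$\rho_r=|B_r|=1-O(\delta^2)$, where $\delta=\sqrt{L/k}$.

\step1{Control the phase from the small primes}
Put $s(p)=g(p)\chi_1(p)p^{it}$. Then
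\[
 B_1=\E_{p\in\cP}s(p)p^{i\tau},\qquad B_2=\E_{p\in\cP}s(p)p^{-i\tau},\qquad
 \bar B_3=\E_{p\in\cP}s(p).
\]
Both $s(p)$ and $s(p)p^{i\tau}$ are within $O(\delta)$ of unimodular
constants in $L^2(\cP)$, and hence so is $p^{i\tau}$. The function
$x(p)=\log p-\E_{p'\in\cP}\log p'$ is bounded. By the prime number theorem
in progressions, its variance is $\gg1$. Therefore $\tau\ll\delta$.

Put $m_l=\E\,sx^l/\E\,s=\E\,x^l+O(\delta)$. Taylor expansion gives
\[
 B_1B_2B_3^2=|B_3|^4\bigl(1-\tau^2(m_2-m_1^2)+O(|\tau|^3)\bigr).
\]
The argument of this number is $O(\delta^3)$, and $k\delta^3=o(1)$. By
\eqref{eq:omega},
\[
 \int d\omega_\chi=\rho^k(1+o(1)).
\]

\step2{Control the phase from the auxiliary primes}
The factor of $\mathcal E(\chi)$ at $\ell$ is
\[
 \tfrac23+\tfrac13\Re s(\ell)+O(\delta\log\ell),
\]
and its main term is at least $1/3$. By \eqref{eq:Dsize},
$\delta\log D=o(1)$. Hence $\mathcal E(\chi)=|\mathcal E(\chi)|(1+o(1))$.

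\step3{Combine the factors}
By Lemma~\ref{lem:singular} and the bound $\|\omega_\chi\|\ll\rho^k$,
\[
 \mathcal E(\chi)\int\mathfrak S\,d\omega_\chi
 =|\mathcal E(\chi)|\,\mathfrak s\,\rho^k(1+O(\theta))+O(e^{-L}).
\]
Choose $\theta$ so that the term $O(\theta)$ has modulus at most $1/2$. Then
every remaining datum contributes a nonnegative real part, up to $O(e^{-L})$.
Since $\Omega$ has bounded measure, $\Re\widehat\mu(g)\ge-O(e^{-L})$ for all
$g$.

Suppose finally that $|g(p)-1|\le1/y$ on $\cP\cup\cL$. Consider the data
with $\chi_1,\chi_2,\psi_0$ trivial, $\nu=0$ and $|t_1|,|t_2|\le k^{-2}$. For
them $\mathfrak s=1$, and both $\mathcal E(\chi)$ and $\rho^k$ are $1+o(1)$.
They contribute $\gg k^{-4}$, which exceeds $1/y$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
\step1{Prove the upper bound}
Take $L=N^{c'}$, with $c'>0$ so small that $N\ge4y^4$. The set $\cL$ of
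Lemma~\ref{lem:aux} has at most $y\le\sqrt N$ elements, each at most $e^y$.
The primes of $\cP$ are at most $\sqrt N$. Propositions~\ref{prop:positive}
and~\ref{prop:transfer} give $h(N,\cS)\ll y^2e^{-L}$. This implies
\eqref{eq:box-upper} with $c=c'/2$.

\step2{Prove the lower bound}
Every leg ratio is $2mn/(m^2+n^2)$ for some coprime positive $m,n$. The
greatest common divisor of its numerator and denominator divides $2$. If the
ratio is composed of primes in $\cS$, then
\[
 \frac m{m+in}+\frac{in}{m+in}=1
\]
is an equation in units of $\Q(i)$ away from $\cS\cup\{2,\infty\}$. By
Evertse's theorem \cite{Evertse}, such a unit equation with $s$ places in a
field of degree $d$ has at most $3\cdot7^{d+2s}$ solutions. So the graph of
leg--hypotenuse pairs on $\Phi_N(\cS)$ has maximum degree $\exp(O(|\cS|))$.
A greedy choice gives an admissible set of density $\exp(-O(|\cS|))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colour}]
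\step1{Prove the upper bound}
Take $N=\lceil(2\log r)^{1/c}\rceil$, with $c$ from Theorem~\ref{thm:box}.
Let $\cS$ consist of $\cL$ and the primes up to $\sqrt N$. Every element of
$\Phi_N(\cS)$ is at most $\exp(2N^2)$. In an $r$-colouring, some colour class
has density at least $1/r>\exp(-N^c)$ in this box, and so is not admissible.
Hence $\LH(r)\le\exp(2N^2)\le\exp((\log r)^C)$.

\step2{Prove the lower bound}
Let $\tau$ denote the divisor function. An integer $x$ is a leg of at most
$\tau(x^2)$ integer right triangles, and the hypotenuse of at most
$4\tau(x^2)$. The graph of leg--hypotenuse pairs on $\{1,\ldots,N\}$
therefore has maximum degree $\exp(O(\log N/\log\log N))$. For
$N\le r^{c\log\log r}$ and small $c$, this is less than $r$. A greedy
$r$-colouring then has admissible colour classes.
\end{proof}

\end{document}
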